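\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Fac}[Thm]{Fact}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\dv}{div}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[K-stability of cubic hypersurfaces]
{Plane sections and K-stability of cubic hypersurfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
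We prove that a cubic hypersurface of dimension $n\ge2$ over an algebraically closed field of odd characteristic is K-semistable, K-polystable or K-stable exactly when its equation has the corresponding property in Geometric Invariant Theory. The same holds in characteristic $2$ for $n\ge8$. The proof bounds the expected vanishing order of an arbitrary divisorial valuation by interpolation at three generic points. It also applies in characteristic $0$, where it gives an elementary proof of a recent theorem.
\end{abstract}

\maketitle

\section{Introduction}

The $\alpha$-invariant of Tian \cite{Tia87}, or global log canonical threshold $\lct(X)$, measures the worst singularity of an effective anticanonical $\mathbb{Q}$-divisor on a Fano variety $X$. Odaka and Sano used it to verify K-stability by algebraic means, without first producing a K\"ahler-Einstein metric.

\begin{Fac}[Odaka-Sano \cite{OS12}]\label{fact:OS}
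In characteristic $0$, an $n$-dimensional $\mathbb{Q}$-Fano variety $X$ with $\lct(X)>\frac{n}{n+1}$ is K-stable.
\end{Fac}

They observed that the characteristic enters their proof only through resolution of singularities, so that the result also holds in positive characteristic up to dimension $3$. However, the criterion does not apply to Fano varieties of large index. A cubic hypersurface $X\subset\PP^{n+1}$ has $\lct(X)\le\frac1{n-1}$, and its K-stability was understood only much later.

\begin{Fac}\label{fact:cubic}
Over $\mathbb{C}$, K-stability and GIT stability of cubic hypersurfaces of dimension $n\ge 2$ coincide.
\end{Fac}

This is due to Tian \cite{Tia90} and Odaka-Spotti-Sun \cite{OSS16} for $n=2$, to Y.~Liu and C.~Xu \cite{LX19} for $n=3$, and to Y.~Liu \cite{Liu22} for $n=4$. The general case was obtained in 2026 by Kong-Shen-Zhao-Zhao and by Pan-Wu. See \cite{LX26} for an account of those two manuscripts and for another treatment of smooth cubics. It also follows from the reduction of Spotti-Sun \cite{SS17} and the volume gap theorem of \cite{OAI26}.

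These proofs identify the K-polystable limit of a family of K-stable cubics. They therefore rest on the existence of such limits, together with estimates of local volumes or the semistability of the tangent sheaf. This requires the minimal model program or K\"ahler geometry, and neither is available in positive characteristic in arbitrary dimension.

Our purpose is to deduce K-stability directly from the equation. We work over an algebraically closed field $k$. The main result is the following.

\begin{Thm}\label{Thm:main}
Let $X=\{f=0\}\subset\PP^{n+1}_k$ be a normal cubic hypersurface with $n\ge2$. If $\chr k=2$, assume that $n\ge8$. Then $(X,-K_X)$ is K-semistable $($resp.\ K-polystable, K-stable$)$ if and only if $f$ is GIT semistable $($resp.\ polystable, stable$)$. Moreover, the stability threshold satisfies $\delta(X)\ge1$ if $f$ is semistable, and $\delta(X)>1$ if $f$ is stable.
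\end{Thm}

\noindent
Normality is automatic for semistable $f$ (Lemma \ref{Lem:normal}). The statement is new in positive characteristic. In characteristic $0$ only the proof is new. It uses no moduli space, no vanishing theorem, and no resolution of singularities beyond dimension $2$.

The theorem provides projective moduli of K-polystable cubics in mixed characteristic, in every dimension.

\begin{Cor}\label{Cor:moduli}
Let $n\ge2$. The K-semistable cubic $n$-folds form an open subscheme of the space of cubics over $\mathbb{Z}[\frac12]$. It has a quotient which is projective over $\mathbb{Z}[\frac12]$ and whose geometric points are the projective equivalence classes of K-polystable cubics. For $n\ge8$ the same holds over $\mathbb{Z}$.
\end{Cor}

It also controls the singularities of semistable cubics.

\begin{Cor}\label{Cor:sing}
Under the assumptions of Theorem \ref{Thm:main}, if $f$ is GIT semistable, then $X$ has canonical singularities and $\lct(X)\ge\frac1{n+1}$.
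\end{Cor}

\begin{Ex}
(i) Smooth cubics are GIT stable \cite{MFK94}, hence K-stable in the range of the theorem.

(ii) The stabilizer of the $3\times3$ determinant acts irreducibly on $k^9$, so the determinant is polystable by \cite{Kem78}. It defines a K-polystable sevenfold with four-dimensional singular locus in every odd characteristic.
\end{Ex}

\begin{Rem}
We do not settle the case $\chr k=2$, $n\le7$. Nor does our method reach the conjecture that all smooth Fano complete intersections are K-polystable (cf.\ \cite{CDG26}). The reasons are explained at the end of the paper.
\end{Rem}

The proof has two steps. To a divisorial valuation $v$ we attach $n+2$ independent generic arcs. Three of them span a plane, which cuts out a cubic curve over a discretely valued field. The reduction of this curve defines two integers $b_0,\Delta\ge0$. Write $A(v)$ for the log discrepancy and $S(v)$ for the expected vanishing order of $\mathcal{O}_X(1)$. The first step is the inequality
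$$
(n+1)S(v)\le A(v)+\tfrac23b_0+\tfrac12\Delta ,
$$
which holds on every normal cubic. The second step shows, for semistable $f$ and $\chr k\ne2$, that
$$
(n-1)(b_0+\Delta)\le3A(v).
$$
The first step is an interpolation determinant argument in the spirit of Bombieri-Pila \cite{BP89} and Heath-Brown \cite{HB02}. The second uses GIT in terms of lattices, as in Koll\'ar \cite{Kol97}, and its main case is a valuative analogue of Zak's bound on secant varieties \cite{Zak93}. The passage from valuations to test configurations follows \cite{BHJ17}, and the implication from K-stability to GIT stability is the argument of Paul-Tian \cite{PT09}.

Section \ref{sec:pre} contains the definitions and the construction of the arcs. Sections \ref{sec:first} and \ref{sec:second} carry out the two steps. Section \ref{sec:proofs} deduces the theorem and its corollaries.

\section{Preliminary}\label{sec:pre}

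Throughout, $n\ge 2$, $N=n+2$, $P=k[X_1,\dots,X_N]$ and $R=P/(f)=\bigoplus_lR_l$. Thus $-K_X=\mathcal{O}_X(n-1)$ and $\dim R_l=3l^n/n!+O(l^{n-1})$.

\subsection{Valuations}
See \cite{Fuj19}, \cite{Li17}, \cite{FO18}, \cite{BJ20} for background. Let $F$ be the order function of a filtration of $R$. A basis $\{s_a\}$ of $R_l$ \emph{diagonalizes} $F$ if $F(\sum c_as_a)=\min_{c_a\ne0}F(s_a)$. Any two filtrations have a common diagonalizing basis. The \emph{total weight} of $F$ is $w_F(l)=\sum_aF(s_a)$ for a diagonalizing basis, and we put
$$
S(F)=\limsup_{l\to\infty}\frac{w_F(l)}{l\dim R_l}.
$$

Let $D$ be a prime divisor on a normal variety $Y$ with a birational morphism to $X$, and let $v=\ord_D$. We evaluate $v$ on $R_l$ by trivializing $\mathcal{O}_X(l)$ at the centre of $v$. Then $0\le v(s)\le Cl$ for all nonzero $s\in R_l$ and some constant $C$. We put $A(v)=1+\ord_D(K_{Y/X})$ and
$$
\beta(v)=A(v)-(n-1)S(v),\qquad \delta(X)=\inf_v\frac{A(v)}{(n-1)S(v)}.
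$$
We extend $A$, $S$ and $\beta$ by homogeneity to the multiples $c\cdot\ord_D$ with $c\ge0$. For nonzero $g\in R_d$ with $d>0$, the subspaces $g^jR_{l-jd}\subset R_l$ give
\begin{equation}\label{eq:ST}
S(v)\ge\frac{v(g)}{(n+1)d}.
\end{equation}
In particular $S(v)>0$. The next lemma will be used for the equality cases.

\begin{Lem}\label{Lem:compare}
Let $F_1,F_2$ be filtrations with $F_i(ss')=F_i(s)+F_i(s')$ and $|F_i(s)|\le C\deg s$ for nonzero homogeneous $s,s'$. If $F_1(g)>F_2(g)$ for some homogeneous $g$, then there is $\epsilon>0$ such that
$w_{F_1}(l)\ge w_{\min(F_1,F_2)}(l)+\epsilon l^{n+1}$ for $l\gg0$.
\end{Lem}

\begin{proof}
Fix a small $\epsilon'>0$ and choose $j$ with $l-j\deg g=\epsilon'l+O(1)$. Then $F_1-F_2\ge\epsilon'l$ on the nonzero elements of $U=g^jR_{l-j\deg g}$. Take a common diagonalizing basis of $R_l$. The span of its members with $F_1-F_2<\epsilon'l$ meets $U$ trivially. Hence at least $\dim U$ members satisfy $F_1-F_2\ge\epsilon'l$.
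\end{proof}

\subsection{K-stability}
Following \cite{LX14}, we use normal test configurations $(\mathcal{X},\mathcal{L})\to\mathb{A}^1$, where $\mathcal{L}$ is a relatively ample $\mathbb{Q}$-line bundle extending $-K_X$. We compactify them trivially over $\infty\in\PP^1$. Put $V=(-K_X)^n$. Up to a positive factor, the Donaldson-Futaki invariant is
$$
\DF(\mathcal{X},\mathcal{L})=\frac1V\Big((K_{\mathcal{X}/\PP^1}+\mathcal{L})\cdot\mathcal{L}^n-\frac{\mathcal{L}^{n+1}}{n+1}\Big)
$$
(\cite{Wan12}, \cite{Oda13}). This formula only uses the first two terms of Riemann-Roch on a normal variety, so it holds in every characteristic. The variety $X$ is \emph{K-semistable} if $\DF\ge0$ always. It is \emph{K-polystable} (resp.\ \emph{K-stable}) if, in addition, $\DF$ vanishes only on product (resp.\ trivial) test configurations.

Write the central fibre as $\mathcal{X}_0=\sum\mu_iE_i$, and let $v_i$ be the restriction of $\mu_i^{-1}\ord_{E_i}$ to $k(X)$. By Abhyankar's inequality, $v_i$ is trivial or a multiple of a divisorial valuation. By $\mathbb{G}_m$-invariance, $\mu_i^{-1}\ord_{E_i}$ is its Gauss extension to $k(X)(t)$ (cf.\ \cite[Section 4]{BHJ17}). Put $m_i=\mu_i(\mathcal{L}^n\cdot E_i)/V>0$, so that $\sum m_i=1$. The following is standard, and we recall the proof to show that it is independent of the characteristic.

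\begin{Prop}\label{Prop:DF}
We have $\DF(\mathcal{X},\mathcal{L})\ge\sum m_i\beta(v_i)$. If equality holds, then $\mathcal{X}_0$ is integral and $\mathcal{X}$ is the degeneration given by the Rees algebra of $v_1$.
\end{Prop}

\begin{proof}
Work on a normal model dominating $\mathcal{X}$ and $X\times\PP^1$. Let $\mu_i\varphi_i$ be the coefficient of $E_i$ in the vertical divisor $\mathcal{L}+K_X$. The valuation $\ord_{E_i}$ is monomial in $t$ and a uniformizer of $v_i$. Hence the coefficient of $E_i$ in $K_{\mathcal{X}/\PP^1}-K_X$ is $\mu_iA(v_i)+\mu_i-1$, and
$$
\DF=\sum m_i\Big(A(v_i)+1-\frac1{\mu_i}+\varphi_i-\frac{\mathcal{L}^{n+1}}{(n+1)V}\Big).
$$
For $s\in R_l$ put $F_i(s)=v_i(s)+\varphi_il/(n-1)$. If $l$ is sufficiently divisible, $t^{-\lambda}s$ is regular along $\mathcal{X}_0$ exactly when $\lambda\le F(s):=\min_iF_i(s)$. So, along such $l$,
$$
\frac{\mathcal{L}^{n+1}}{(n+1)V}=(n-1)\lim_l\frac{w_F(l)}{l\dim R_l}\le(n-1)S(v_i)+\varphi_i .
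$$
This gives the inequality. In the case of equality all $\mu_i$ are $1$, and all $F_i$ coincide by Lemma \ref{Lem:compare}. Since $v_i$ determines $E_i$, there is only one component.
\end{proof}

\subsection{GIT and lattices}
Choose linear coordinates $X_a$ and integer weights $w=(w_a)$, and put $W=\sum w_a$. Let $w(f)$ be the least weight of a monomial of $f$, and let $f_w$ be the sum of the terms of this weight. By the Hilbert-Mumford criterion \cite{MFK94}, $f$ is semistable if and only if $Nw(f)\le3W$ for all such choices. It is stable if and only if this inequality is strict whenever the $w_a$ are not all equal.

The weights induce a filtration of $R$, again denoted by $w$, with $\gr_wR=P/(f_w)$. Counting monomials gives
\begin{equation}\label{eq:Sw}
(n+1)S(w)=W-\tfrac13w(f),
\end{equation}
and here the upper limit is a limit.

\begin{Lem}\label{Lem:normal}
A semistable cubic is integral and normal.
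\end{Lem}

\begin{proof}
A cubic with a linear factor is destabilized by $w=(1,0,\dots,0)$. Suppose that it is integral but not normal, hence singular in codimension one. A general plane section is an integral cubic curve, so it has at most one singular point. Thus the cubic is singular along a linear subspace of codimension two in $\PP^{n+1}$, and $w=(1,1,0,\dots,0)$ destabilizes it.
\end{proof}

Let $\KK\supset k$ be a discretely valued field with valuation ring $\OO\supset k$ and valuation $\val$. For lattices $M$ and $M'=gM$ in a $\KK$-vector space, put $[M:M']=\val(\det g)$. This index is additive along filtrations, and it is nonnegative if $M'\subset M$.

For a lattice $M\subset\KK^N$, put $\deg M=[\OO^N:M]$. For a form $h$, let $\val_M(h)$ be the least valuation of its coefficients in a basis of $M$. Since the residue field is infinite, this is also the least valuation of its values on $M$. These quantities are unchanged by finite extensions of $\KK$.

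\begin{Lem}\label{Lem:lattice}
If $f$ is semistable, then $N\val_M(f)\le3\deg M$ for every lattice $M\subset\KK^N$.
\end{Lem}

\begin{proof}
Take an $\SL_N$-invariant $I$ of degree $d>0$ with $I(f)\in k^\times$. For $M=g\OO^N$, take valuations in $I(f\circ g)=(\det g)^{3d/N}I(f)$.
\end{proof}

\subsection{Generic discs}\label{subsec:discs}
Fix $v=\ord_D$. Choose coordinates $X_a$ which diagonalize $v$ on $R_1$, and put $w_a=v(X_a)\ge0$. We may assume $w_1=0$. We write $df_x(e)$ for the derivative of $f$ at $x$ in the direction $e$.

\begin{Lem}\label{Lem:discs}
There are an algebraically closed field $\kappa\supset k$ and, for $\OO=\kappa[[t]]$ and $\KK=\kappa((t))$, vectors
$x_1(z),\dots,x_N(z)\in\OO[[z_1,\dots,z_n]]^N$ with $f(x_i(z))=0$ and the following properties. Write $x_i=x_i(0)$, and write $\partial_jx_i$ for the derivatives at $z=0$.
\begin{enumerate}
\item[(i)] For nonzero $s\in R_l$, the series $s(x_i(z))$ is $t^{v(s)}$ times a unit.
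\item[(ii)] The lattice $L=\bigoplus_at^{w_a}\OO$ contains all coefficients of all $x_i(z)$, and $x_1,\dots,x_N$ is a basis of $L$.
\item[(iii)] For every $e\in\KK^N$,
$$\val\det(x_i,\partial_1x_i,\dots,\partial_nx_i,e)=A(v)+\val df_{x_i}(e).$$
\item[(iv)] Every permutation of the $x_i$ is induced by a $k$-automorphism of $\kappa$.
\item[(v)] The plane spanned by $x_1,x_2,x_3$ meets $X_\KK$ in a smooth cubic curve $E$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\tau_1\in\mathcal{O}_{Y,D}$ be a uniformizer, and let $\tau_2,\dots,\tau_n$ lift a separating transcendence basis of $k(D)$. These are \'etale coordinates at the generic point of $D$. Let $\sigma$ be an indeterminate, and let $\kappa$ be an algebraic closure of the fraction field of the domain $k(D)(\sigma)^{\otimes_kN}$. Denote the $i$-th embedding of $k(D)(\sigma)$ by $c\mapsto c^{(i)}$.

By \'etaleness, the $i$-th embedding of $k(D)$ lifts uniquely to a $k$-homomorphism $\mathcal{O}_{Y,D}\to\OO[[z]]$ with
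$$
\tau_1\mapsto t(\sigma^{(i)}+z_1),\qquad\tau_j\mapsto\bar\tau_j^{(i)}+z_j\quad(j\ge2).
$$
Let $x_i(z)$ be the image of $(X_a/X_1)_a$. Properties (i) and (iv) are clear.

The Poincar\'e residue form in the chart $X_1\ne0$ generates $\omega_X$. At $D$ it is a unit times $\tau_1^{A(v)-1}d\tau_1\wedge\dots\wedge d\tau_n$, so it pulls back to a unit times $t^{A(v)}dz_1\wedge\dots\wedge dz_n$. This is (iii).

For a basis $\{s_a\}$ of $R_l$ diagonalizing $v$, the leading coefficient of $s_a(x_i)$ is $c_a^{(i)}$, where the $c_a\in k(D)(\sigma)$ are linearly independent over $k$. For $l=1$ this gives $\det(c_a^{(i)})\neq0$, which proves (ii). It also shows that no nonzero element of $R_l^{\otimes3}$ vanishes at $(x_1,x_2,x_3)$. So this triple lies over the generic point of $X^3$. A general plane is spanned by three points of $X$, hence our plane is generic. As $X$ is normal, (v) follows from Bertini's theorem.
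\end{proof}

Since $f(x_i)=0$, we can write
$$
f\Big(\sum u_ix_i\Big)=\sum_{i\ne j}a_{ij}u_i^2u_j+\sum_{i<j<h}a_{ijh}u_iu_ju_h,\qquad a_{ij}=df_{x_i}(x_j).
$$
By (iv), the numbers $b=\val(a_{ij})$ and $b'=\val(a_{ijh})$ do not depend on the indices. By (v), $b$ is finite. We put
$$
b_0=\min(b,b')=\val_L(f)=w(f)\ge0.
$$
The vectors $x_1,\partial_1x_1,\dots,\partial_nx_1,x_2$ lie in $L$, so (iii) gives
\begin{equation}\label{eq:W}
W=\deg L\le A(v)+b .
\end{equation}

The curve $E$ has the primitive equation
$$
G(u_1,u_2,u_3)=t^{-b_0}f(u_1x_1+u_2x_2+u_3x_3).
$$
A bar denotes reduction modulo $t$, and $p_1,p_2,p_3$ are the coordinate points of the plane.

Suppose first that $b\le b'$. Then all monomials $u_i^2u_j$ with $i\neq j$ occur in $\bar G$. So $\bar E=\{\bar G=0\}$ is smooth at each $p_i$, and a line contained in $\bar E$ passes through at most one of the $p_i$. Thus $\bar E$ is reduced, and it is as in one of the first two cases below. In this way we assign to $v$ a type and an integer $\Delta\ge0$.

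\medskip\noindent
\emph{Type I.} We have $b\le b'$, and each component of $\bar E$ of degree $d$ contains exactly $d$ of the $p_i$. We put $\Delta=0$.

\smallskip\noindent
\emph{Type II.} We have $b\le b'$, and $\bar E$ is the union of a smooth conic through all the $p_i$ and a line through none. We let $\Delta\ge1$ be the largest integer such that $G\equiv\ell q\pmod{t^\Delta}$ for a linear form $\ell$ and a quadratic form $q$ over $\OO$. It is finite, because some polynomial vanishing on all reducible cubics does not vanish at $G$.

\smallskip\noindent
\emph{Type III.} We have $b>b'$, so that $\bar E$ is the coordinate triangle. We put $\Delta=b-b'$.

\section{The vanishing orders and plane sections}\label{sec:first}

The first step does not need semistability.

\begin{Prop}\label{Prop:first}
On a normal cubic hypersurface, every divisorial valuation $v$ satisfies
$$
(n+1)S(v)\le A(v)+\tfrac23b_0+\tfrac12\Delta .
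$$
\end{Prop}

We reduce it to a question about $E$. Reading the indices modulo $3$, the function
$$
\eta_i=t^{b_0-b}\,u_{i+1}/u_i
$$
is a local parameter of $E$ at $p_i$, because $a_{i,i+2}\ne0$. Let $\Lambda_j$ be the degree $j$ part of $\OO[u_1,u_2,u_3]/(G)$, a lattice in $H^0(E,\mathcal{O}(j))$. The map
\begin{equation}\label{eq:jetE}
H^0(E,\mathcal{O}(j))\longrightarrow\bigoplus_{i=1}^3\KK[\eta_i]/(\eta_i^{j+1}),\qquad s\mapsto(s/u_i^j)_i,
\end{equation}
is injective, since a nonzero section has only $3j$ zeros. Let $\Lambda_j'$ be the lattice of sections whose image has coefficients in $\OO$. Proposition \ref{Prop:first} is the combination of Lemmas \ref{Lem:interpolation} and \ref{Lem:curve} below.

\subsection{Interpolation at three points}

\begin{Lem}\label{Lem:interpolation}
If $[\Lambda_j':\Lambda_j]\le\frac12\theta j^2+O(j)$, then
$(n+1)S(v)\le A(v)+\frac23b_0+\frac13\theta$.
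\end{Lem}

\begin{proof}
Complete $x_1,x_2,x_3$ to a basis of $\KK^N$ of determinant $1$. Let $u_1,u_2,u_3,y_1,\dots,y_{n-1}$ be the dual coordinates. Consider the space of jets
$$
J_l=\bigoplus_{i=1}^3\mathcal{O}_{X_\KK}(l)\otimes\mathcal{O}_{X_\KK,x_i}/\mathfrak{m}_{x_i}^{l+1}
$$
and the evaluation map from $U_l=R_l\otimes_k\KK$ to $J_l$. The functions $\zeta=(\eta_i,y_1/u_i,\dots,y_{n-1}/u_i)$ are local coordinates at $x_i$.

Filter both spaces by the powers of the ideal $(y_1,\dots,y_{n-1})$. The initial form of $f$ is $t^{b_0}G$, so
$$
\gr U_l=\bigoplus_{|\gamma|\le l}y^\gamma H^0(E,\mathcal{O}(l-|\gamma|)).
$$
The graded evaluation map is the direct sum of the maps (\ref{eq:jetE}) with $j=l-|\gamma|$. Hence $U_l$ embeds in $J_l$. Its codimension is $3\binom{l+n}{n}-\dim R_l=O(l^{n-1})$.

We compare two lattices in $J_l$. The lattice $\Gamma$ consists of the jets whose expansions along the $x_i(z)$ have coefficients in $\OO$ up to order $l$. The lattice $\Gamma'$ is spanned by the monomials $u_i^l\zeta^\alpha$ with $|\alpha|\le l$. By Lemma \ref{Lem:discs} (i),
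\begin{equation}\label{eq:split}
w_v(l)\le[\Gamma\cap U_l:\Gamma'\cap U_l]+[\Gamma'\cap U_l:R_l\otimes\OO].
\end{equation}

\emph{The first term.} Apply Lemma \ref{Lem:discs} (iii) with $e=x_{i+2}$. It shows that the Jacobian matrix $\mathsf{J}=\partial\zeta/\partial z$ at $z=0$ satisfies
$$
\val\det\mathsf{J}=A(v)+b+(b_0-b)=A(v)+b_0.
$$
The matrix expressing the $u_i^l\zeta^\alpha$ in the monomials in $z$ is block triangular, and its diagonal blocks are the symmetric powers of $\mathsf{J}$. Therefore
$$
[\Gamma:\Gamma']=3\binom{l+n}{n+1}(A(v)+b_0).
$$

Substitute $z=t^c\mathsf{J}^{-1}z'$, with $c$ large and independent of $l$. Then $u_i$ becomes a unit of $\OO[[z']]$, and the components of $t^{-c}\zeta-z'$ lie in $(z')^2\OO[[z']]$. So the monomials in $z'$ span the same lattice as the $u_i^l(t^{-c}\zeta)^\alpha$. Undoing the two linear substitutions, we get $t^{Cl}\Gamma\subset\Gamma'\subset t^{-Cl}\Gamma$ for a constant $C$. Thus the images of $\Gamma$ and $\Gamma'$ in $J_l/U_l$ have index $O(l^n)$, and
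$$
[\Gamma\cap U_l:\Gamma'\cap U_l]=3(A(v)+b_0)\frac{l^{n+1}}{(n+1)!}+O(l^n).
$$

\emph{The second term.} Indices depend only on determinant lines, so we may identify $\det U_l$ with $\det\gr U_l$. Put $\Lambda=\bigoplus y^\gamma\Lambda_{l-|\gamma|}$. We have $\gr(\Gamma'\cap U_l)\subset\bigoplus y^\gamma\Lambda'_{l-|\gamma|}$, and hence
$$
[\Gamma'\cap U_l:\Lambda]\le\sum_{j=0}^l\binom{l-j+n-2}{n-2}[\Lambda_j':\Lambda_j]\le\theta\frac{l^{n+1}}{(n+1)!}+O(l^n).
$$

It remains to compare $\Lambda$ with $R_l\otimes\OO$. Multiplication by $f$ identifies $\det U_l$ with $\det P_l\otimes(\det P_{l-3})^{-1}\otimes\KK$, compatibly with passing to the associated graded spaces. Under this identification, $\det(R_l\otimes\OO)$ is the lattice given by the monomial bases. We may take the monomials in $(u,y)$, because $\SL_N$ acts trivially on $\det P_l$ and $\det P_{l-3}$. The lattice $\det\Lambda$ is obtained from the same bases, using multiplication by $G$ instead of $t^{b_0}G$. Consequently
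$$
[\Lambda:R_l\otimes\OO]=-b_0\dim P_{l-3}=-b_0\frac{l^{n+1}}{(n+1)!}+O(l^n).
$$

Dividing (\ref{eq:split}) by $l\dim R_l$ now gives $3(n+1)S(v)\le3A(v)+2b_0+\theta$.
\end{proof}

\subsection{The index on the plane cubic}

\begin{Lem}\label{Lem:curve}
The hypothesis of Lemma \ref{Lem:interpolation} holds with $\theta=0$, $\Delta$, $\frac32\Delta$ in types I, II, III respectively.
\end{Lem}

\begin{proof}
Let $\mathcal{E}=\{G=0\}\subset\PP^2_\OO$. In types I and II, its completed local ring at $p_i\in\bar E$ is $\OO[[\eta_i]]$, so $\Lambda_j\subset\Lambda_j'$.

\emph{Type I.} A section of $\mathcal{O}_{\bar E}(j)$ vanishing to order $j+1$ at each $p_i$ vanishes on every component, for degree reasons. Thus (\ref{eq:jetE}) is injective modulo $t$, and $\Lambda_j'=\Lambda_j$.

\emph{Type II.} The surface $\mathcal{E}$ is normal, since its generic fibre is smooth and its special fibre is reduced. Write $\bar E=C+C'$, where $C$ is the conic and $C'$ is the line. We use Mumford's rational intersection numbers of Weil divisors with $C$ and $C'$ (\cite{Mum61}, defined on a resolution \cite{Lip78}). They agree with the usual ones for Cartier divisors, and they are nonnegative for effective divisors without common components.

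We first claim that
\begin{equation}\label{eq:CC}
C\cdot C'\ge1/\Delta .
\end{equation}
Write $G=\ell q+t^\Delta g$. By the maximality of $\Delta$ we have $\bar g\notin(\bar\ell,\bar q)$. So the divisors of $\bar g$ and $\bar\ell$ on $C$ have a common part of degree at most $1$. After replacing $(q,g)$ by $(q+t^\Delta q',g-\ell q')$ for a general quadratic form $q'$, we may assume that
$$
\sum_{p\in C\cap C'}\ord_p(\bar g|_C)\le1.
$$
Now $\dv(q)=\Delta C+H$, where $H$ is the horizontal cycle of the finite flat $\OO$-scheme $\{q=g=0\}$. As $\OO$ is complete, the part $H'$ of $H$ which meets $C'$ has degree at most $1$ over $\OO$. Hence $H\cdot C'\le H'\cdot(C+C')\le1$. Since $\dv(q)\cdot C'=2$, the claim follows.

Next we show that every $s\in\Lambda_j'$ has $\ord_C(s)\ge0$. Suppose instead that $\ord_C(s)=-h<0$. Then $t^hs$ is regular near each $p_i$. Its restriction to $C$ is nonzero and vanishes to order at least $j+1$ at each $p_i$. So $s$ has at least $3(j+1)$ zeros on $E$, which is impossible.

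Choose a basis $s_1,s_2,\dots$ of $\Lambda_j$ such that the $t^{-\lambda_h}s_h$ form a basis of $\Lambda_j'$, with $\lambda_1\ge\lambda_2\ge\dots\ge0$. Suppose that $\lambda_h>0$. There is a nonzero $\kappa$-linear combination $s$ of $s_1,\dots,s_h$ vanishing at $h-1$ given points of $C'\setminus C$. It satisfies $\ord_C(s)\ge\lambda_h$. It does not vanish along $C'$, because $\bar s\ne0$. By (\ref{eq:CC}),
$$
j=\dv(s)\cdot C'\ge\lambda_h/\Delta+h-1.
$$
Summing over $h$ gives $[\Lambda_j':\Lambda_j]\le\frac12\Delta j(j+1)$.

\emph{Type III.} The monomials $u^\alpha$ of degree $j$ not divisible by $u_1u_2u_3$ form a basis of $\Lambda_j$. We claim that the elements
\begin{equation}\label{eq:mon}
t^{-\Delta(j-\max_i\alpha_i)}u^\alpha
\end{equation}
form a basis of $\Lambda_j'$.

At $p_1$ put $u_2/u_1=t^\Delta\eta$ and $u_3/u_1=t^\Delta\xi$, so that $\eta=\eta_1$. Then
$$
t^{-2\Delta}G/u_1^3\equiv c_1\eta+c_2\xi+c_3\eta\xi\pmod t,\qquad c_1,c_2,c_3\in\kappa^\times.
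$$
So $\xi\in\OO[[\eta]]$, and $\bar\xi=-c_1\eta/(c_2+c_3\eta)$. Thus every element (\ref{eq:mon}) has an integral expansion at $p_1$. Its reduction is zero unless $\alpha_1=\max\alpha_i$. The remaining elements reduce to the functions $1$, $\eta^a$ and $\bar\xi^a$ with $1\le a\le j/2$.

The functions $\eta$ and $\bar\xi$ on $\PP^1$ each have one simple pole, at different points. So a nontrivial combination of the functions above is nonzero and has at most $j$ poles. It cannot vanish to order $j+1$ at $\eta=0$. The same argument applies at $p_2$ and $p_3$. Hence the elements (\ref{eq:mon}) have integral jets which are linearly independent modulo $t$, and the claim follows. We conclude that
$$
[\Lambda_j':\Lambda_j]=3\Delta\sum_{a=0}^j\min(a,j-a)=\tfrac34\Delta j^2+O(j).\qedhere
$$
\end{proof}

\begin{Ex}
A line on a smooth cubic surface has type I with $A=b_0=1$, and Proposition \ref{Prop:first} gives the exact value $S=\frac59$. The blow up of an Eckardt point on a smooth cubic $n$-fold has type I with $A=n$ and $b_0=3$. The bound $S\le\frac{n+2}{n+1}$ is again an equality, by (\ref{eq:Sw}).
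\end{Ex}

\section{Estimates of the log discrepancies}\label{sec:second}

The second step is where semistability enters.

\begin{Prop}\label{Prop:second}
Assume that $f$ is semistable. Then
$$
(n-1)(b_0+\Delta)\le3A(v),
$$
except possibly when $\chr k=2$ and $v$ has type III. In that case, $(n-1)(b_0+\Delta)\le3A(v)+\frac32\Delta$.
\end{Prop}

By Lemma \ref{Lem:lattice}, it is enough to find a lattice $M$, over a finite extension of $\KK$, such that
\begin{equation}\label{eq:goal}
\val_M(f)\ge b_0+\Delta,\qquad\deg M\le A(v)+b_0+\Delta .
\end{equation}
In the exceptional case we allow an extra $\frac12\Delta$ in the second inequality. In type I we take $M=L$ and use (\ref{eq:W}).

\subsection{Type II}
Here $b_0=b$. We show that the factorization on one plane extends to the whole space. Put $\Phi(u)=t^{-b}f(\sum_{i=1}^Nu_ix_i)$, and work modulo $t^\Delta$.

By Lemma \ref{Lem:discs} (iv), for every triple $I\subset\{1,\dots,N\}$ the restriction of $\Phi$ to the corresponding coordinate plane is a product $\ell_Iq_I$. The coefficients $\ell_{I,i}$ of the linear form $\ell_I$ are units. As $\Phi$ contains no cubes, $q_I$ contains no squares. Comparing the coefficients of $u_i^2u_j$ and $u_iu_j^2$ gives
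$$
\ell_{I,i}/\ell_{I,j}=a_{ij}/a_{ji}\qquad(i,j\in I,\ i\ne j).
$$
So the units $a_{ij}/a_{ji}$ form a cocycle. After rescaling, all $\ell_I$ are restrictions of a single form $\ell=\sum\ell_iu_i$ with unit coefficients. The coefficient of $u_iu_j$ in $q_I$ is then $t^{-b}a_{ij}/\ell_i$, which does not depend on $I$. Hence the $q_I$ are restrictions of a single quadratic form $q$. Every cubic monomial involves at most three variables, so $\Phi\equiv\ell q\pmod{t^\Delta}$.

The lattice $M=\{e\in L\mid\ell(e)\equiv0\pmod{t^\Delta}\}$ has degree $W+\Delta$. It satisfies (\ref{eq:goal}) by (\ref{eq:W}).

\subsection{Type III}
Here $b=b_0+\Delta$. Put $\phi=t^{-b_0}f$, which is integral on $L$. In this subsection all congruences are modulo $t^\Delta$. Let
$$
T(e,e',e'')=d\phi_{e+e'}(e'')-d\phi_e(e'')-d\phi_{e'}(e'')
$$
be the symmetric trilinear form of $\phi$. It satisfies $T(e,e,e')=2\,d\phi_e(e')$, and $T(x_1,x_2,x_3)$ is a unit.

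For $i=1,2$, let $B_i$ be the $\OO$-span of $x_i,\partial_1x_i,\dots,\partial_nx_i$, and put $L_i=B_i+t^\Delta L\subset L$. Since $L_i$ contains $t^\Delta x_3$, Lemma \ref{Lem:discs} (iii) gives
\begin{equation}\label{eq:Li}
\deg L_i\le A(v)+b+\Delta .
\end{equation}

\begin{Lem}\label{Lem:taylor}
For $y\in L_i$ and $e\in L$, we have
$$
d\phi_{x_i}(e)\equiv0,\qquad T(x_i,y,e)\equiv0,\qquad d\phi_y(x_i)\equiv0,\qquad\phi(y)\equiv0.
$$
\end{Lem}

\begin{proof}
Write $x=x_i$. The first congruence holds on the basis $x_1,\dots,x_N$ of $L$. Evaluating it on the coordinate basis of $L$, we get $\val\frac{\partial f}{\partial X_a}(x)\ge b-w_a$. By Lemma \ref{Lem:discs} (i), the same bound holds for all coefficients of $\frac{\partial f}{\partial X_a}(x(z))$. Therefore $d\phi_{x(z)}(e)\equiv0$ for all $e\in L$.

We may assume that $y=c_0x+\sum c_j\partial_jx\in B_i$. Consider the series
$$
\gamma(\varepsilon)=(1+c_0\varepsilon)\,x(c_1\varepsilon,\dots,c_n\varepsilon)=x+\varepsilon y+\varepsilon^2y_2+\varepsilon^3y_3+\cdots .
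$$
Its coefficients lie in $L$, and it satisfies $\phi(\gamma)=0$ and $d\phi_\gamma(e)\equiv0$. The coefficient of $\varepsilon$ in the last relation is $T(x,y,e)\equiv0$. The coefficients of $\varepsilon^2$ and $\varepsilon^3$ in $\phi(\gamma)=0$ are
$$
d\phi_x(y_2)+d\phi_y(x)=0,\qquad d\phi_x(y_3)+T(x,y,y_2)+\phi(y)=0 .
$$
These give the remaining two congruences.
\end{proof}

Thus $L_1$ satisfies the first condition in (\ref{eq:goal}), but its degree may be too large by $\Delta$. We recover this amount by using $L_1$ and $L_2$ together.

After adjoining $t^{1/2}$, choose vectors $e_a$ and numbers $\alpha_a\in\frac12\mathbb{Z}$ such that $\{t^{\alpha_a}e_a\}$ is a basis of $L_1$ and $\{t^{-\alpha_a}e_a\}$ is a basis of $L_2$. Let $M_0$ be the lattice spanned by the $e_a$. Then $M_0\subset L_1+L_2$, and $\deg M_0\le A(v)+b+\Delta$ by (\ref{eq:Li}). For every form $h$,
\begin{equation}\label{eq:mid}
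\val_{M_0}(h)\ge\tfrac12\big(\val_{L_1}(h)+\val_{L_2}(h)\big).
\end{equation}
In particular $\phi\equiv0$ on $M_0$. By Lemma \ref{Lem:taylor} and the symmetry of $T$,
$$
\val T(x_i,e_a,e_{a'})\ge\Delta+|\alpha_a-\alpha_{a'}|.
$$
So the bilinear forms $T(x_i,\cdot,\cdot)$ are $\equiv0$ on $M_0$. The linear form $T(x_1,x_2,\cdot)$ is $\equiv0$ on $L_1$ and on $L_2$, hence also on $M_0$.

\begin{Lem}\label{Lem:quadratic}
There is a sublattice $M_1\subset M_0$ such that $d\phi_y(x_1)\equiv d\phi_y(x_2)\equiv0$ for all $y\in M_1$. We can take $M_1=M_0$ if $\chr k\ne2$, and $[M_0:M_1]\le\frac12\Delta$ if $\chr k=2$.
\end{Lem}

\begin{proof}
If $\chr k\ne2$, then $d\phi_y(x_i)=\frac12T(x_i,y,y)\equiv0$ on $M_0$.

Let $\chr k=2$. The quadratic form $y\mapsto d\phi_y(x_i)$ has valuation at least $\frac12\Delta$ on $M_0$, by Lemma \ref{Lem:taylor} and (\ref{eq:mid}). Its polar form $T(x_i,\cdot,\cdot)$ is $\equiv0$. After a finite extension of $\KK$, it is therefore congruent to $\lambda_i^2$, where $\lambda_i$ is a linear form with $\val_{M_0}(\lambda_i)\ge\frac14\Delta$. Each of the two conditions $\val\lambda_i(y)\ge\frac12\Delta$ defines a sublattice of index at most $\frac14\Delta$. We take their intersection.
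\end{proof}

Now put $M=M_1+\OO x_1+\OO x_2$. For $y\in M_1$ and $c_1,c_2\in\OO$,
\begin{align*}
\phi(y+c_1x_1+c_2x_2)={}&\phi(y)+\sum_ic_i\,d\phi_y(x_i)+\sum_ic_i^2\,d\phi_{x_i}(y)\\
&+c_1c_2T(x_1,x_2,y)+\phi(c_1x_1+c_2x_2).
\end{align*}
Every term is $\equiv0$, so $\val_M(f)\ge b_0+\Delta$.

To bound the degree, consider the linear forms $h_i=T(x_i,x_3,\cdot)$ for $i=1,2$. By Lemma \ref{Lem:taylor} and (\ref{eq:mid}), they have valuation at least $\frac12\Delta$ on $M_0$. Moreover $h_i(x_i)\equiv0$, while $h_1(x_2)=h_2(x_1)$ is a unit. So $(h_1,h_2)$ induces a surjection
$$
M/M_1\longrightarrow(\OO/t^{\Delta/2}\OO)^2 .
$$
Hence $[M:M_1]\ge\Delta$, and $\deg M\le A(v)+b+[M_0:M_1]$. This proves (\ref{eq:goal}), with the stated allowance in characteristic $2$, and finishes the proof of Proposition \ref{Prop:second}. \qed

\begin{Ex}
Let $X$ be the secant cubic of one of the four complex Severi varieties, so that $n=4,7,13,25$. The blow up of its singular locus has type III, with $b_0=0$, $\Delta=1$ and $A=1,2,4,8$ respectively. Proposition \ref{Prop:second} is an equality in all four cases.
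\end{Ex}

\section{Proofs}\label{sec:proofs}

We first combine the two steps into a statement about valuations.

\begin{Prop}\label{Prop:beta}
Under the assumptions of Theorem \ref{Thm:main}, let $f$ be semistable and let $v$ be a divisorial valuation.
\begin{enumerate}
\item[(i)] We have $\beta(v)\ge0$.
\item[(ii)] If $\beta(v)=0$, then $v$ is the filtration of $R$ induced by the weights $w_a=v(X_a)$ of Subsection \ref{subsec:discs}, and $Nw(f)=3W$.
\item[(iii)] If $f$ is stable, then $\delta(X)>1$.
\end{enumerate}
\end{Prop}

\begin{proof}
Proposition \ref{Prop:first} gives
\begin{equation}\label{eq:beta}
(n+1)\beta(v)\ge\tfrac23\big(3A(v)-(n-1)(b_0+\Delta)\big)+\tfrac{n-1}6\Delta .
\end{equation}
By Proposition \ref{Prop:second}, the right hand side is at least $\frac{n-1}6\Delta$ if $\chr k\ne2$, and at least $\frac{n-7}6\Delta$ if $\chr k=2$. Under our assumptions, therefore,
\begin{equation}\label{eq:betaDelta}
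(n+1)\beta(v)\ge\tfrac16\Delta\ge0 .
\end{equation}
This proves (i).

Suppose that $\beta(v)=0$. Then $\Delta=0$, so $v$ has type I and $b=w(f)$. The inequalities $Nb\le3W\le3(A(v)+b)$ and the inequality of Proposition \ref{Prop:first} must all be equalities. By (\ref{eq:Sw}) we get $S(v)=S(w)$.

Since $Nw(f)=3W$, the form $f_w$ lies in the closure of the $\SL_N$-orbit of $f$. So it is semistable, and $P/(f_w)$ is a domain by Lemma \ref{Lem:normal}. Thus $w(ss')=w(s)+w(s')$ on $R$. As $w\le v$ and $S(w)=S(v)$, Lemma \ref{Lem:compare} gives $w=v$. This proves (ii).

Let $f$ be stable. As the coordinates vary, only finitely many sets of monomials occur in $f$. So there is $0<\epsilon<3$ such that $Nw(f)\le(3-\epsilon)W$ for all coordinates and all weights with $\min w_a=0$. By (\ref{eq:W}) we have $W\le A(v)+b_0+\Delta$, and hence
$$
(n-1)b_0\le(3-\epsilon)A(v)+3\Delta .
$$
Substituting this into (\ref{eq:beta}) gives $(n+1)\beta(v)\ge\frac23\epsilon A(v)-\frac{n+3}2\Delta$. Together with (\ref{eq:betaDelta}), we obtain $\beta(v)\ge\epsilon'A(v)$ for some $\epsilon'>0$ independent of $v$. This proves (iii).
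\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Let $f$ be semistable. Then $\delta(X)\ge1$ and $X$ is K-semistable, by Propositions \ref{Prop:beta} and \ref{Prop:DF}. The same propositions show that a nontrivial test configuration with $\DF=0$ is the degeneration of $f$ to $f_w$, for nonconstant weights with $Nw(f)=3W$.

If $f$ is stable, there are no such weights. So $X$ is K-stable, and $\delta(X)>1$ by Proposition \ref{Prop:beta} (iii).

If $f$ is polystable, then $f_w$ lies in the orbit of $f$. We use the following result \cite[Theorem 3.3]{BMRT13}: if a reductive group acts on an affine variety and $\lim_{t\to0}\lambda(t)x$ lies in the orbit of $x$, then it lies in the orbit of $x$ under the unipotent radical of the parabolic subgroup of $\lambda$. That subgroup preserves the filtration of $R_1$. So $f$ is weighted homogeneous in suitable coordinates with the same weights, and the test configuration is a product. Thus $X$ is K-polystable.

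For the converse, take coordinates and weights $w$, and let $\mathcal{X}_w$ be the degeneration of $f$ to $f_w$. It is a hypersurface in a projective bundle over $\PP^1$. If $H$ is the tautological class and $\mathcal{X}_\infty$ is a fibre, then on $\mathcal{X}_w$
$$
H^{n+1}=3W-w(f),\qquad K_{\mathcal{X}_w/\PP^1}+(n-1)H=(W-w(f))\mathcal{X}_\infty .
$$
Normalization subtracts the effective conductor from the canonical class. So the normalization of $\mathcal{X}_w$, polarized by $(n-1)H$, satisfies
$$
\DF\le\frac{2\,(3W-Nw(f))}{3(n+1)} .
$$
Hence K-semistability implies that $f$ is semistable.

If $f$ is semistable and $Nw(f)=3W$, then $\{f_w=0\}$ is normal by Lemma \ref{Lem:normal}. So $\mathcal{X}_w$ is normal, and $\DF=0$. It is nontrivial if $w$ is nonconstant. Thus K-stability implies that $f$ is stable.

Finally, suppose that $f$ is semistable but its orbit is not closed. By \cite{Kem78} we can choose $w$, with $Nw(f)=3W$, so that $f_w$ lies in an orbit of smaller dimension. Then $\{f_w=0\}$ is not projectively equivalent to $X$, so $\mathcal{X}_w$ is not a product. Thus K-polystability implies that $f$ is polystable.
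\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:moduli}]
By Seshadri \cite{Ses77}, the semistable cubics form an open subscheme of the space of cubics over $\mathbb{Z}$. Its quotient by $\SL_N$ is projective over $\mathbb{Z}$, and the geometric points of the quotient are the closed semistable orbits. Now apply Lemma \ref{Lem:normal} and Theorem \ref{Thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:sing}]
For every $v=\ord_D$, the integer $A(v)$ is at least $(n-1)S(v)>0$. So $X$ is canonical. By (\ref{eq:ST}), every effective $\mathbb{Q}$-divisor $\Theta\sim_{\mathbb{Q}}-K_X$ satisfies
$$
v(\Theta)\le(n+1)(n-1)S(v)\le(n+1)A(v).\qedhere
$$
\end{proof}

We end with the limits of the argument. The first step depends on the fact that a plane is spanned by three points and that the $l$-jets at three points have the same asymptotic dimension as $R_l$. For hypersurfaces of higher degree this count fails, and we have no substitute for it.

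The characteristic is used only in Lemma \ref{Lem:quadratic}. In characteristic $2$, the inequality (\ref{eq:beta}) still gives $\beta(v)\ge0$ on a semistable cubic when $n=7$, and in every dimension when $v$ has type I or II. This suggests the following.

\begin{Conj}
Theorem \ref{Thm:main} also holds for $\chr k=2$ and $2\le n\le7$.
\end{Conj}

\begin{thebibliography}{BMRT13}

\bibitem[BMRT13]{BMRT13} M.~Bate, B.~Martin, G.~R\"ohrle, R.~Tange, Closed orbits and uniform $S$-instability in geometric invariant theory, Trans. Amer. Math. Soc. 365 (2013).

\bibitem[BJ20]{BJ20} H.~Blum, M.~Jonsson, Thresholds, valuations, and K-stability, Adv. Math. 365 (2020).

\bibitem[BP89]{BP89} E.~Bombieri, J.~Pila, The number of integral points on arcs and ovals, Duke Math. J. 59 (1989).

\bibitem[BHJ17]{BHJ17} S.~Boucksom, T.~Hisamoto, M.~Jonsson, Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs, Ann. Inst. Fourier 67 (2017).

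\bibitem[CDG26]{CDG26} L.~Campo, K.~DeVleming, T.~Duarte Guerreiro, K-stability of complete intersections, arXiv:2608.09293.

\bibitem[Fuj19]{Fuj19} K.~Fujita, A valuative criterion for uniform K-stability of $\mathbb{Q}$-Fano varieties, J. Reine Angew. Math. 751 (2019).

\bibitem[FO18]{FO18} K.~Fujita, Y.~Odaka, On the K-stability of Fano varieties and anticanonical divisors, Tohoku Math. J. 70 (2018).

\bibitem[HB02]{HB02} D.~R.~Heath-Brown, The density of rational points on curves and surfaces, Ann. of Math. 155 (2002).

\bibitem[Kem78]{Kem78} G.~Kempf, Instability in invariant theory, Ann. of Math. 108 (1978).

\bibitem[Kol97]{Kol97} J.~Koll\'ar, Polynomials with integral coefficients, equivalent to a given polynomial, Electron. Res. Announc. Amer. Math. Soc. 3 (1997).

\bibitem[Li17]{Li17} C.~Li, K-semistability is equivariant volume minimization, Duke Math. J. 166 (2017).

\bibitem[LX14]{LX14} C.~Li, C.~Xu, Special test configuration and K-stability of Fano varieties, Ann. of Math. 180 (2014).

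\bibitem[Lip78]{Lip78} J.~Lipman, Desingularization of two-dimensional schemes, Ann. of Math. 107 (1978).

\bibitem[LX26]{LX26} K.~Liu, H.~Xu, K\"ahler-Einstein metrics on quartic hypersurfaces, arXiv:2611.38927.

\bibitem[Liu22]{Liu22} Y.~Liu, K-stability of cubic fourfolds, J. Reine Angew. Math. 786 (2022).

\bibitem[LX19]{LX19} Y.~Liu, C.~Xu, K-stability of cubic threefolds, Duke Math. J. 168 (2019).

\bibitem[Mum61]{Mum61} D.~Mumford, The topology of normal singularities of an algebraic surface and a criterion for simplicity, Publ. Math. IH\'ES 9 (1961).

\bibitem[MFK94]{MFK94} D.~Mumford, J.~Fogarty, F.~Kirwan, Geometric Invariant Theory, 3rd ed., Springer, 1994.

\bibitem[Oda13]{Oda13} Y.~Odaka, A generalization of the Ross-Thomas slope theory, Osaka J. Math. 50 (2013).

\bibitem[OS12]{OS12} Y.~Odaka, Y.~Sano, Alpha invariant and K-stability of $\mathbb{Q}$-Fano varieties, Adv. Math. 229 (2012).

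\bibitem[OSS16]{OSS16} Y.~Odaka, C.~Spotti, S.~Sun, Compact moduli spaces of del Pezzo surfaces and K\"ahler-Einstein metrics, J. Differential Geom. 102 (2016).

\bibitem[OAI26]{OAI26} OpenAI, The ordinary-double-point gap in every dimension, preprint (2026), github.com/openai/math.

\bibitem[PT09]{PT09} S.~T.~Paul, G.~Tian, CM stability and the generalized Futaki invariant II, Ast\'erisque 328 (2009).

\bibitem[Ses77]{Ses77} C.~S.~Seshadri, Geometric reductivity over arbitrary base, Adv. Math. 26 (1977).

\bibitem[SS17]{SS17} C.~Spotti, S.~Sun, Explicit Gromov-Hausdorff compactifications of moduli spaces of K\"ahler-Einstein Fano manifolds, Pure Appl. Math. Q. 13 (2017).

\bibitem[Tia87]{Tia87} G.~Tian, On K\"ahler-Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$, Invent. Math. 89 (1987).

\bibitem[Tia90]{Tia90} G.~Tian, On Calabi's conjecture for complex surfaces with positive first Chern class, Invent. Math. 101 (1990).

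\bibitem[Wan12]{Wan12} X.~Wang, Height and GIT weight, Math. Res. Lett. 19 (2012).

\bibitem[Zak93]{Zak93} F.~L.~Zak, Tangents and Secants of Algebraic Varieties, Amer. Math. Soc., 1993.

\end{thebibliography}

\end{document}
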